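\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{vanishing}{Vanishing Theorem}
\newtheorem*{finiteness}{Finiteness Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Br}{\mathbf B}
\newcommand{\Cg}{\mathbf C}
\newcommand{\Dg}{\mathbf D}
\newcommand{\At}{\widetilde{\mathbf A}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ham}{\mathsf H}
\newcommand{\s}{\sigma}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Unitary cohomology of classical Artin groups]
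{Unitary cohomology of classical Artin groups:\\
spherical types $A,C,D$ and affine type $\widetilde A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Arnold's finiteness theorem, the braid group $\Br_n$ has the rational
cohomology of a circle. We prove that, in a range of degrees linear in
$n$, the same holds for every subgroup of finite index on whose cosets
a standard generator acts with odd order $m$. The slope of the range
depends only on $m$. More generally, let $L$ be a unitary
representation of $\Br_n$, of any dimension, without invariant vectors.
We prove that $H^q(\Br_n;L)$ vanishes in a linear range, provided that
the spectrum of a generator, apart from the eigenvalue $1$, stays at a
fixed distance from $\pm1$. From this we determine the cohomology with
such coefficients, in a linear range, for the Artin groups of types
$C$, $D$ and $\widetilde A$.
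\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the cohomology of braid groups with arbitrary
unitary coefficients, and in particular the rational cohomology of
finite coverings of the space of polynomials without multiple roots.
We show that in low degrees this cohomology is controlled by a condition
on one operator, the monodromy around the discriminant. The
representation need not belong to a sequence defined for all $n$, and
our bounds do not depend on its dimension. The other families of Artin
groups that we consider are then reduced to the braid groups.

\subsection*{Historical Background}
Arnold \cite{Arnold} proved in 1970 that $H^q(\Br_n;\ZZ)$ is finite for
$q\ge2$. These groups were computed by Fuchs \cite{Fuchs}, Cohen
\cite{Cohen} and Weinstein \cite{W78}, and Goryunov \cite{Gor} treated
types $C$ and $D$. Recently Weinstein \cite{W} expressed the integral
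cohomology of all classical spherical and affine Artin groups, except
those of type $\widetilde A$, through that of the braid groups.
For local systems of rank one, see \cite{DPS,CMS}.

Much less is known about subgroups of finite index. The most studied
examples are the fundamental groups of components of Hurwitz spaces,
whose cohomology governs the Cohen--Lenstra heuristics over function
fields. Ellenberg, Venkatesh and Westerland \cite{EVW} proved
homological stability for a class of these spaces. Landesman and Levy
\cite{LL1,LL2} extended this result and computed the stable homology.
These theorems are the closest predecessors of ours. They concern the
sequence of coverings attached to a fixed finite group or rack, on which
their stable range depends.

For arithmetic groups there are uniform statements. Borel's stable range
\cite{Borel} is the same for all subgroups of finite index, and Bader
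and Sauer \cite{BS} proved vanishing theorems for arbitrary unitary
coefficients. In degree one such a theorem is Kazhdan's property~(T).
For recent work on that property for mapping class groups and their
quotients, see \cite{Nowak,Yang}. No unconditional statement of this kind
can hold for $\Br_n$, because the pure braid group has first Betti
number $\binom n2$. In that example a generator has the eigenvalue $-1$
on the coefficient module. We show that uniform vanishing holds when
this eigenvalue is excluded quantitatively.

\subsection*{Conventions and Notation}
We write $\Cg_n,\Dg_n,\At_n$ for the Artin groups of types
$C,D,\widetilde A$ with $n$ generators. In these groups and in $\Br_n$,
all standard generators are conjugate to one of them, $\s_1$. The only
exception is the special generator $\tau$ of $\Cg_n$.
For $0<\theta\le1$, we call a unitary representation on a Hilbert space
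\emph{$\theta$-admissible} if the spectrum of $\s_1$ lies in
\[
\Sigma_\theta:=\{1\}\cup\{z\in\CC:\ |z|=1,\ |z^2-1|\ge\theta\}.
\]
Nothing is assumed about $\tau$. Cohomology always means ordinary,
unreduced group cohomology.

\subsection*{Unitary Cohomology of the Classical Families}
Recall that $\At_n$ is a normal subgroup of $\Cg_n$ with quotient $\ZZ$.
There is also a natural homomorphism $\Cg_{n-1}\to\Dg_n$, described in
Section~\ref{secD}.

\begin{vanishing}
For every $\theta$ there is a constant $\kappa$ with the following
property. Let $G$ be one of the groups in the table, let $L$ be a
$\theta$-admissible representation of $G$ with $L^G=0$, and let
$n\ge\kappa(q+1)$. Then $H^q(G;L)$ is as follows:
\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c||c|c|c|c|}\hline
$G$&$\Br_n$&$\At_n$&$\Cg_n$&$\Dg_n$\\ \hline\hline
$H^q(G;L)$&$0$&$0$&$H^q\bigl(\Cg_n;L^{\At_n}\bigr)$&
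$H^{q-2}\bigl(\Cg_{n-1};L^{\At_{n-1}}\bigr)$\\ \hline
if $\dim L<\infty$&$0$&$0$&$0$&
$H^{q-2}(\Cg_{n-1};\CC)\otimes L^{\Cg_{n-1}}$\\ \hline
\end{tabular}
\end{center}
\end{vanishing}

This statement collects Theorems \ref{thB}, \ref{thC}, \ref{thA} and
\ref{thD}. Applied to permutation representations, it extends Arnold's
theorem to finite coverings.

\begin{finiteness}
For every odd $m$ there is a constant $\kappa$ with the following
property. Let $G$ be $\Br_n$, $\Cg_n$ or $\At_n$, and let
$\Gamma\subset G$ be any subgroup of finite index that contains all
conjugates of $\s_1^m$. Then restriction is an isomorphism
\[
H^q(G;\QQ)\cong H^q(\Gamma;\QQ)\qquad\text{for } n\ge\kappa(q+1).
\]
In particular, for $G=\Br_n$ the group $H^q(\Gamma;\ZZ)$ is finite
whenever $2\le q\le n/\kappa-1$.
\end{finiteness}

The Finiteness Theorem is false for every even $m$. In the Vanishing
Theorem, the range cannot be better than linear and its slope must
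depend on $\theta$; see Remark~\ref{sharp}. Our proof uses compactness
once and gives no explicit value of $\kappa$. We do not treat torsion or
the families $\widetilde B,\widetilde C,\widetilde D$.

\subsection*{The Method}
We first prove a spectral gap that is uniform in $n$. It implies that the
projections onto the invariants of large standard braid subgroups
satisfy certain commutation relations, up to a very small error.
These relations yield a Weitzenb\"ock formula on a two-sided Koszul
complex, and a marked version of the Fuchs complex converts this formula
into the vanishing of cohomology.

Several ideas come from earlier work. The passage from spectral
estimates to vanishing goes back to Garland \cite{Garland}. The one-sided
Koszul complex appears in \cite{EVW}, and a two-sided one is central to
\cite{LL1}. The rescaling of almost invariant vectors to a harmonic
cocycle follows Shalom \cite{Shalom}. The partial shifts and commuting
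squares of Lemma~\ref{tame}(a) belong to the braided de Finetti theory of
\cite{GK,EGK}. The approximation of a stationary cocycle by coboundaries
is analogous to Varadhan's lemma on closed forms \cite{Var}. The use of
Chebyshev polynomials in Corollary~\ref{square} is familiar from spin
chains \cite{GH}. We prove everything that we need from these sources.

\subsection*{Organization of the Paper}
Sections \ref{secPre} and \ref{secF} contain the algebraic preliminaries,
and Sections \ref{secW}--\ref{secGap} contain the estimates.
Braid groups are treated in Section~\ref{secB}, and the other families
in Sections \ref{secC} and \ref{secD}. The Appendix lists four standard
facts from analysis, referred to as (A1)--(A4).

\section{Artin Groups, Admissible Representations, and the Salvetti Complex}
\label{secPre}

Let $n\ge3$. The group $\Cg_n$ is generated by
$\Br_n=\langle\s_1,\dots,\s_{n-1}\rangle$ and an element $\tau$, which
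commutes with $\s_2,\dots,\s_{n-1}$ and satisfies
$(\tau\s_1)^2=(\s_1\tau)^2$. Put $T:=\tau\s_1\cdots\s_{n-1}$.
Then $T^n$ is central, and
\begin{equation}\label{cyc}
\s_j=T^{j-1}\s_1T^{1-j}
\end{equation}
for $1\le j<n$. We use \eqref{cyc} to define $\s_j$ for all $j\in\ZZ/n$.
Two of these elements satisfy the braid relation if their indices are
adjacent, and commute otherwise. They generate a copy of $\At_n$, which
is the kernel of the exponent sum of $\tau$, and
$\Cg_n=\At_n\rtimes\langle T\rangle$; see \cite{KP}.
Every representation of $\Br_n$ becomes one of $\Cg_n$ on setting
$\tau=1$.

Fix $\theta$ from now on, and write \emph{admissible} for
$\theta$-admissible. Let $Q_j$ be the orthogonal projection onto
$\ker(\s_j-1)^\perp$. In an admissible representation, the spectral
theorem gives
\begin{equation}\label{adm}
\theta\|Q_jv\|\le\|\s_j^2v-v\|\le2\|\s_jv-v\|\le4\|Q_jv\|.
\end{equation}

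For an element $w$ of a Coxeter group, let $\ell(w)$ be its length and
$\s_w$ its positive reduced lift to the Artin group.

\begin{theorem}[\cite{Deligne,Sal,DS}]\label{salvetti}
Let $(W,S)$ be a finite Coxeter system, with $S$ linearly ordered, and let
$L$ be a module over its Artin group $G$. Then $H^*(G;L)$ is the
cohomology of the complex $\bigoplus_{J\subset S}L\cdot J$, graded by
$|J|$, with differential
\[
\partial(v\cdot J)=\sum_{s\notin J}(-1)^{|\{t\in J:\,t<s\}|}
\Bigl(\sum_w(-1)^{\ell(w)}\s_wv\Bigr)\cdot(J\cup\{s\}).
\]
Here $w$ runs over the shortest representatives of the cosets in
$W_{J\cup\{s\}}/W_J$. Restriction to the subgroup generated by
$S'\subset S$ is induced by discarding the summands with
$J\not\subset S'$.
\end{theorem}

We also use Arnold's theorem \cite{Arnold}: for $n\ge2$, the space
$H^q(\Br_n;\CC)$ is $\CC$ for $q=0,1$ and is zero for $q\ge2$.
The generator in degree one is the exponent sum, which is preserved by
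restriction to $\Br_{n-1}$.

\medskip\noindent
\textsc{Conventions and List of Notations:}
\smallskip

\noindent
\begin{tabular}{@{}lp{0.8\textwidth}@{}}
$C$&A positive constant depending only on $\theta$. Its value may
change from line to line.\\
$\Br_a,\ \Br'_c$&The braid groups on the first $a$ and on the last $c$
strands.\\
$\Br_\ZZ$&The braid group with generators $\s_l$, $l\in\ZZ$.\\
$\s_i\cdots\s_j$&A product of consecutive generators. An empty product
is $1$.
\end{tabular}
\smallskip

The \emph{mirror image} of a statement is obtained by reversing the
order of the generators. This operation preserves admissibility.

\section{The Fuchs Complex}\label{secF}

For $s,t\ge0$, let $S_{s,t}:=\sum_w(-1)^{\ell(w)}\s_w\in\ZZ[\Br_{s+t}]$,
where $w$ runs over the shortest representatives of
$\mathfrak S_{s+t}/(\mathfrak S_s\times\mathfrak S_t)$.
Encode subsets of generators of $\Br_n$ by compositions of $n$, and
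change the signs of the basis elements as in \cite[Section~2]{W}.
The complex of Theorem~\ref{salvetti} then becomes the \emph{Fuchs
complex} with coefficients in $L$; compare \cite{ETW}. It is spanned by
the elements $v\,e(n_1,\dots,n_l)$ of degree $n-l$, and
\begin{equation}\label{fuchs}
\partial\bigl(v\,e(n_1,\dots,n_l)\bigr)=
\sum_{i=1}^{l-1}(-1)^i\bigl(S_{n_i,n_{i+1}}v\bigr)\,
e(n_1,\dots,n_i+n_{i+1},\dots,n_l).
\end{equation}
Here $S_{n_i,n_{i+1}}$ is placed on the strands of the two merged parts.
The \emph{stabilization operator} $\St$ deletes a last part equal to $1$
and annihilates all other compositions. It induces restriction from
$\Br_n$ to $\Br_{n-1}$.

Formula \eqref{fuchs} also defines a differential on sequences with one
\emph{marked} part $\underline p$, where $p=0$ is allowed. A merged part
is marked if one of its constituents was. The identity $\partial^2=0$
follows from the associativity of shuffles.

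\begin{definition}
Let $\mathrm N(n;L)$ be the complex spanned by the elements
$v\,e(n_1,\dots,n_l,\underline p)$ with $v\in L$.
Let $\mathrm M(n;L)$ be the complex spanned by the elements
\[
v\,e(n_1,\dots,n_l,\underline p,\underbrace{1,\dots,1}_{c}),
\qquad v\in L^{\Br'_c}.
\]
In both cases the parts add up to $n$. With $a:=n_1+\dots+n_l$, the
degree is $a-l+p$. For $r\le n$, let $\mathrm M_r(n;L)$ be the quotient
of $\mathrm M(n;L)$ by the terms with $c<r$.
\end{definition}

Merging two of the last $c$ parts gives zero, since $S_{1,1}=1-\s$.
Thus $\mathrm M(n;L)$ is indeed a complex.

\begin{lemma}\label{acyc}
The complex $\mathrm N(n;L)$ is acyclic for $n\ge1$. If $L^{\Br_n}=0$,
then $\mathrm M_r(n;L)$ is acyclic.
\end{lemma}

\begin{proof}
In $\mathrm N(n;L)$, merging the last two parts maps the terms with $p=0$
bijectively onto the subcomplex of terms with $p\ge1$. Hence
$\mathrm N(n;L)$ is the cone of an isomorphism. The filtration of
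$\mathrm M_r(n;L)$ by $c$ has quotients $\mathrm N(n-c;L^{\Br'_c})$.
These are acyclic for $c<n$, and the quotient with $c=n$ is $L^{\Br_n}$.
\end{proof}

Given $a$ and $p$, define for $0\le i\le p$ the braids
\begin{equation}\label{RL}
R_i:=\s_{a+i+1}\s_{a+i+2}\cdots\s_{a+p},\qquad
\Lambda_i:=\s_{a+i-1}\cdots\s_{a+1}\s_a .
\end{equation}
Thus $R_p=\Lambda_0=1$. These braids insert a strand, from the right or
from the left, into the $i$-th gap of the strands $a+1,\dots,a+p$. Put
\[
d_R:=\sum_{i=0}^p(-1)^iR_i=(-1)^pS_{p,1},\qquad
d_\Lambda:=\sum_{i=0}^p(-1)^i\Lambda_i=S_{1,p}.
\]

\begin{lemma}\label{ss}
For $n\ge1$ there is a spectral sequence converging to zero with
\begin{equation}\label{ss1}
E_1^{p,q}=H^q(\Br_{n-p};L),\qquad d_1=\pm d_\Lambda\St^*.
\end{equation}
If $L^{\Br_n}=0$, there is a spectral sequence converging to zero with
\begin{equation}\label{ss2}
E_1^{p,q}=\bigoplus_{a+p+c=n,\ c\ge r}H^q\bigl(\Br_a;L^{\Br'_c}\bigr),
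\qquad d_1=(-1)^q\bigl(d_R-d_\Lambda\St^*\bigr).
\end{equation}
Here $d_R$ lowers $c$ by one, and $d_\Lambda\St^*$ lowers $a$ by one.
\end{lemma}

\begin{proof}
Filter the complexes of Lemma~\ref{acyc} by $p$. The part of $\partial$
that preserves $p$ is the Fuchs differential of $\Br_a$. In
$\mathrm M_r$, the part that raises $p$ by one is
$(-1)^{a-q}(S_{1,p}\St-S_{p,1})$, because $l=a-q$. To obtain the signs
in \eqref{ss2}, multiply the summand $(a,p,c)$ by
$(-1)^{a+p(a+1)+p(p-1)/2}$. In $\mathrm N$ only the term
$S_{1,p}\St$ occurs.
\end{proof}

\section{A Weitzenb\"ock Formula}\label{secW}

We use the operators \eqref{RL} in three settings: the \emph{finite
line} $\Br_n$, the \emph{infinite line} $\Br_\ZZ$, and the \emph{circle}
$\At_n$. The generators $\s_l$ are indexed by $\{1,\dots,n-1\}$, by
$\ZZ$, and by $\ZZ/n$, respectively. On the circle we assume $p\le n-4$.
Fix an admissible representation in one of these settings.

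\begin{definition}
Let $W_{a,p}$ be the subspace fixed by all generators except possibly
$\s_a,\dots,\s_{a+p}$. Let $P_{a,p}$ be the orthogonal projection onto
it.
\end{definition}

On the finite line, $W_{a,p}=L^{\Br_a\times\Br'_c}$ with $c=n-a-p$.
The braids \eqref{RL} define isometric embeddings
\[
R_i:W_{a,p}\to W_{a,p+1},\qquad \Lambda_i:W_{a,p}\to W_{a-1,p+1}.
\]
The adjoint of each embedding is the inverse braid followed by $P_{a,p}$.

\begin{lemma}\label{rel}
Let $0\le i\le j<p$ and $X,Y\in\{R,\Lambda\}$. Then $Y_{j+1}X_i=X_iY_j$
on $W_{a,p-1}$. On $W_{a,p}$, whenever the operators are defined,
\begin{align*}
\|R_{j+1}^*R_i-R_iR_j^*\|&\le\|P_{a,p}\s_{a+p}P_{a,p}-P_{a,p-1}\|,\\
\|\Lambda_{j+1}^*\Lambda_i-\Lambda_i\Lambda_j^*\|
&\le\|P_{a,p}\s_aP_{a,p}-P_{a+1,p-1}\|,\\
\|R_{j+1}^*\Lambda_i-\Lambda_iR_j^*\|&\le\|P_{a-1,p}P_{a,p}-P_{a,p-1}\|,\\
\|\Lambda_{j+1}^*R_i-R_i\Lambda_j^*\|&\le\|P_{a+1,p}P_{a,p}-P_{a+1,p-1}\|.
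\end{align*}
On the finite or infinite line, the last two right-hand sides are zero.
\end{lemma}

\begin{proof}
Shift the indices so that $a=0$. Put $\rho=\s_{j+1}\cdots\s_{p-1}$ and
$\lambda=\s_j\cdots\s_1$. The braid relations give
\begin{align*}
(\s_{i+1}\cdots\s_p)\,\rho&=(\s_{j+2}\cdots\s_p)(\s_{i+1}\cdots\s_p),\\
(\s_{i-1}\cdots\s_0)\,\rho&=\rho\,(\s_{i-1}\cdots\s_0),\\
(\s_{i+1}\cdots\s_p)\,\lambda&=(\s_{j+1}\cdots\s_1)(\s_{i+2}\cdots\s_p).
\end{align*}
Since $\s_p$ fixes $W_{0,p-1}$, these identities and the mirror image of
the first prove $Y_{j+1}X_i=X_iY_j$.

The projection $P_{a,p}$ commutes with $\s_l$ for $a<l<a+p$. Hence the
same identities give, on $W_{0,p}$,
\begin{align*}
R_{j+1}^*R_i-R_iR_j^*
&=\s_{i+1}\cdots\s_{p-1}\,(P_{0,p}\s_p-P_{0,p-1})\,\rho^{-1},\\
R_{j+1}^*\Lambda_i-\Lambda_iR_j^*
&=\s_{i-1}\cdots\s_0\,(P_{-1,p}-P_{0,p-1})\,\rho^{-1},\\
\Lambda_{j+1}^*R_i-R_i\Lambda_j^*
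&=\s_{i+2}\cdots\s_p\,(P_{1,p}-P_{1,p-1})\,\lambda^{-1}.
\end{align*}
Both $\rho$ and $\lambda$ preserve $W_{0,p}$. This proves three of the
bounds. The bound for $\Lambda,\Lambda$ follows from the first by taking
the mirror image and the adjoint. On a line and for $p\ge0$, the
projection $P_{a,p}$ is a product of two commuting projections, one for
each side. The projections for each side are nested, which gives the
last assertion.
\end{proof}

\begin{lemma}\label{weitz}
Let $K^p$ be Hilbert spaces, let $D_0,\dots,D_p:K^p\to K^{p+1}$ be
bounded operators, and put $d=\sum(-1)^iD_i$. For $0\le i\le j<p$ and
$z\in K^p$, set $\Omega_{ij}:=D_iD_j^*-D_{j+1}^*D_i$ and
\[
\Omega(z):=\re\Bigl(\sum_i\langle\Omega_{ii}z,z\rangle+
2\sum_{i<j}(-1)^{i+j}\langle\Omega_{ij}z,z\rangle\Bigr).
\]
Then
\[
\|dz\|^2+\|d^*z\|^2=\Omega(z)+\frac12\Bigl(\|D_0z\|^2+
\sum_{i=0}^{p-1}\|D_{i+1}z-D_iz\|^2+\|D_pz\|^2\Bigr).
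\]
In particular, $\|D_iz\|^2\le2(p+1)\bigl(\|dz\|^2+\|d^*z\|^2-\Omega(z)\bigr)$
for every $i$.
\end{lemma}

\begin{proof}
Expand both squares on the left. In $\|d^*z\|^2$, replace $D_iD_j^*$ by
$D_{j+1}^*D_i+\Omega_{ij}$ for $i\le j$. The terms
$\langle D_iz,D_jz\rangle$ with $j\ge i+2$ cancel. There remains
\[
\Omega(z)+\sum_{i=0}^p\|D_iz\|^2-\re\sum_{i=0}^{p-1}\langle D_iz,D_{i+1}z\rangle,
\]
which equals the right-hand side. The last assertion follows from the
Cauchy--Schwarz inequality.
\end{proof}

The next lemma shows how the absence of the eigenvalue $-1$ is used.

\begin{lemma}\label{pass}
Let $z\in W_{a,p}$ and $z'\in W_{a+1,p}$, and suppose that
$\|R_iz-\Lambda_iz'\|\le\mu$ for $0\le i\le p$. Then
$\|\s_lz-z\|\le C(p+1)\mu$ for every generator $\s_l$.
\end{lemma}

\begin{proof}
Take $a=0$ and put $f_i=R_iz-\Lambda_iz'$. Since $R_i=\s_{i+1}R_{i+1}$
and $\Lambda_{i+1}z'=\s_{i+1}\Lambda_iz'$, we have
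\[
\s_{i+1}f_i-f_{i+1}=(\s_{i+1}^2-1)R_{i+1}z .
\]
By \eqref{adm},
$\|R_iz-R_{i+1}z\|=\|(\s_{i+1}-1)R_{i+1}z\|\le4\mu/\theta$.
As $R_pz=z$, every $R_iz$ lies within $4p\mu/\theta$ of $z$. This proves
the assertion for $\s_1,\dots,\s_p$. The vector $R_0z$ lies within $\mu$
of $z'$, which is fixed by $\s_0$. This proves it for $\s_0$.
The other generators fix $z$.
\end{proof}

\section{Representations of the Infinite Braid Group}\label{secInf}

Consider an admissible representation of $\Br_\ZZ$. Let $P_j$ be the
orthogonal projection onto the vectors fixed by all $\s_l$ with $l\ge j$.
These projections increase with $j$, so the projections
$\Delta_j:=P_{j+1}-P_j$ are mutually orthogonal.

\begin{definition}
A vector $v$ is \emph{right tame} if $P_jv\to v$ as $j\to\infty$.
\emph{Left tame} is the mirror image of this notion.
\end{definition}

The right tame vectors form a closed $\Br_\ZZ$-invariant subspace, and so
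do the left tame vectors.

\begin{lemma}\label{tame}
{\rm(a)} We have $P_{j+1}\s_jP_{j+1}=P_j$, and
$\Delta_j\,\s_j\cdots\s_{l-1}P_l=0$ for $l>j$.

{\rm(b)} If $\sum_{l\ge1}l^2\|Q_lv\|^2<\infty$, then $v$ is right tame.
\end{lemma}

\begin{proof}
We work in the closure of the space of vectors with
$\sum_{l\ge1}\|Q_lv\|<\infty$. It is $\Br_\ZZ$-invariant, and it contains
the ranges of all $P_j$ and the vector in (b). On it the strong limits
\[
\alpha_j:=\lim_{l\to\infty}\s_j\s_{j+1}\cdots\s_l
\]
exist. They are isometries, $\alpha_j=\s_j\alpha_{j+1}$, and
$\alpha_j\to1$ strongly as $j\to\infty$. Moreover,
$\alpha_j\s_l=\s_{l+1}\alpha_j$ for $l\ge j$. Apply this relation to
$\s_k\cdots\s_l$ and to its inverse, which tends weakly to $\alpha_k^*$.
We obtain
\begin{equation}\label{shift}
\alpha_j\alpha_k=\alpha_{k+1}\alpha_j,\qquad
\alpha_j\alpha_k^*=\alpha_{k+1}^*\alpha_j\qquad(j\le k).
\end{equation}
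Put $E_j=\alpha_j\alpha_j^*$. By \eqref{shift},
$E_{k+1}\alpha_j=\alpha_jE_k$ for $j\le k$. Thus $E_{k+1}$ preserves the
range of $E_j$, and the projections $E_j$ commute.

Suppose that $E_kv=v$ for all $k\ge j$. By \eqref{shift},
$\langle\alpha_kv,\alpha_{k+1}v\rangle=\langle E_kv,v\rangle=\|v\|^2$,
so $\alpha_kv=\alpha_{k+1}v$ for $k\ge j$. Hence all these vectors equal
$v$, and $\s_kv=v$ for $k\ge j$. The converse is clear. Therefore
$P_j=\prod_{k\ge j}E_k$.

For $v,v'$ in the range of $P_{j+1}$, we now have
\[
\langle\s_jv,v'\rangle=\langle\alpha_jv,\alpha_{j+1}v'\rangle
=\langle E_jv,v'\rangle=\langle P_jv,v'\rangle .
\]
Also, $\s_j\cdots\s_{l-1}P_l=\alpha_jP_l$ and
$\Delta_j\alpha_j=P_{j+1}(1-E_j)\alpha_j=0$. This proves (a). Finally,
\[
\|v-P_jv\|^2\le\sum_{k\ge j}\|v-E_kv\|^2\le\sum_{k\ge j}\|v-\alpha_kv\|^2
\le4\sum_{k\ge j}\Bigl(\sum_{l\ge k}\|Q_lv\|\Bigr)^2 .
\]
By (A1), the last expression is the tail of a convergent series.
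This proves (b).
\end{proof}

\begin{lemma}\label{half}
If $v$ is right tame, then
$\|v-P_jv\|^2\le C\sum_{l\ge j}\|Q_lv\|^2$ for every $j$.
\end{lemma}

\begin{proof}
Fix $t$, and write $\s=\s_t$, $u=\Delta_tv$, $u'=\Delta_{t+1}v$. Since
$\s$ commutes with $P_{t+2}-P_t$, we have
$\|(\s^{\pm1}-1)(u+u')\|\le2\|Q_tv\|$. By Lemma~\ref{tame}(a), both
$\s u$ and $\s^{-1}u$ are orthogonal to $u$. Consequently,
\[
\re\langle u',\s^{\pm1}u\rangle=\re\langle\s^{\mp1}(u+u'),u\rangle
\ge\|u\|^2-2\|Q_tv\|\,\|u\| .
\]
The same orthogonality gives $\|\s u-u\|^2=2\|u\|^2$, so that
$\|Q_tu\|^2\ge\|u\|^2/2$. By \eqref{adm},
\[
\Bigl\|\frac{\s u+\s^{-1}u}2\Bigr\|^2=\|u\|^2-\frac14\|\s^2u-u\|^2
\le\beta^2\|u\|^2,\qquad\beta:=\sqrt{1-\theta^2/8}<1 .
\]
Combining the two estimates, we find
$\|\Delta_tv\|\le\beta\|\Delta_{t+1}v\|+2\|Q_tv\|$. It remains to take
$\ell^2$-norms over $t\ge j$ and to use $\sum_{t\ge j}\Delta_tv=v-P_jv$.
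\end{proof}

\section{A Uniform Spectral Gap}\label{secGap}

For a unitary representation $L$ of $\Cg_n$ or $\Br_n$, put
$\Ham:=\sum_{j\in\ZZ/n}Q_j$. This operator commutes with $T$. Its kernel
is $L^{\At_n}$ in the first case and $L^{\Br_n}$ in the second.

\begin{theorem}\label{gap}
There are $\gamma\in(0,1)$ and $n_0\ge3$, depending only on $\theta$,
with the following property. For $n\ge n_0$ and every admissible
representation of $\Cg_n$ or $\Br_n$, the spectrum of $\Ham$ is disjoint
from $(0,\gamma)$.
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence of admissible representations of
groups $\Cg_n$, with $n\to\infty$, in which $\Ham$ has spectral values
$\lambda>0$ tending to zero.

\smallskip\noindent
\textbf{1.} \emph{Passage to a limit.}
By (A2), we may assume that in each representation $\Ham$ and $T$ have a
common eigenvector $x$, with $\Ham x=\lambda x$. Multiply $T$ by a scalar
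of modulus one so that $Tx=x$. Put $y_j=Q_jx=T^jy_0$, and normalize $x$
by $\|y_0\|=1$. The numbers $g(l):=\re\langle y_0,y_l\rangle$ satisfy
\[
\sum_{l\in\ZZ/n}g(l)=\lambda,\qquad
g(l)=\|Q_ly_0\|^2\ge0\quad(l\ne0,\pm1).
\]
Now pass to an ultraproduct. We obtain an admissible representation of
$\Br_\ZZ$, a unitary operator $T$ with $T\s_jT^{-1}=\s_{j+1}$, and unit
vectors $y_j=T^jy_0=Q_jy_j$. For each fixed braid $h$ the vectors $hx-x$
are bounded. They define a cocycle $b$ on $\Br_\ZZ$ with
\[
b(hh')=b(h)+hb(h'),\qquad b_j:=b(\s_j)=(\s_j-1)y_j .
\]
The limit function $g$ on $\ZZ$ is even and positive definite, and
$g(l)=\|Q_ly_0\|^2$ for $|l|\ge2$. By Fatou's lemma, it is summable and
$\sum g(l)\le0$. Positive definiteness gives $\sum g(l)\cos l\xi\ge0$ for
all real $\xi$. Hence $\sum g(l)=0$, and
\[
\sum_{|l|\ge2}g(l)(1-\cos l\xi)\le-2g(1)(1-\cos\xi)\le2(1-\cos\xi).
\]
Dividing by $\xi^2/2$ and letting $\xi\to0$, we get
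\begin{equation}\label{moment}
\sum_{|l|\ge2}l^2g(l)\le2 .
\end{equation}
For a finitely supported real sequence $\chi$, we also have
\[
\Bigl\|\sum_j\chi_jy_j\Bigr\|^2=-\frac12\sum_{j,l}(\chi_j-\chi_l)^2g(l-j)
\le\sum_j(\chi_{j+1}-\chi_j)^2 .
\]
Take $\chi_j=\max\{0,1-|j|/M\}$ and let $M\to\infty$. It follows that
\begin{equation}\label{harm}
\sum_{j\in\ZZ}\langle v,y_j\rangle=0
\quad\text{whenever the series converges absolutely.}
\end{equation}

By \eqref{moment} and Lemma~\ref{tame}(b), the vectors $y_j$ are tame on
both sides. We restrict to the closed $\Br_\ZZ$-invariant subspace that
they generate. From now on, every vector is tame on both sides.

\smallskip\noindent
\textbf{2.} \emph{A modification of the cocycle.}
Fix $M\ge1$. Put $h_t=\s_t\cdots\s_{t+M-1}$ and
$v_t=-\Delta_tb(h_t)=T^tv_0$. Define
\[
b'_j:=b_j-\sum_{t\in\ZZ}(\s_j-1)v_t .
\]
The terms with $t<j$ vanish. For $t\ge j+2$, the operator $\s_j$ commutes
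with $h_t$ and $\Delta_t$, and the cocycle identity gives
\begin{equation}\label{term}
(\s_j-1)v_t=\Delta_t(1-h_t)b_j .
\end{equation}
For these $t$, Lemmas \ref{tame}(a) and \ref{half} imply
\begin{equation}\label{tail}
\|\Delta_th_tb_j\|^2\le\|b_j-P_{t+M}b_j\|^2\le C\sum_{u\ge t+M}g(u-j).
\end{equation}
The vectors \eqref{term} are mutually orthogonal, so the series defining
$b'_j$ converges by \eqref{moment}. Summing it, we obtain
\begin{equation}\label{bprime}
b'_j=\bigl[P_{j+2}b_j-(\s_j-1)(v_j+v_{j+1})\bigr]
+\sum_{t\ge j+2}\Delta_th_tb_j .
\end{equation}
The vector in brackets lies in the range of $P_{j+2}$.

We have $b'_{j+1}=Tb'_j$ and $Q_jb'_j=b'_j$. Since $b-b'$ is a pointwise
limit of coboundaries, $b'$ satisfies the cocycle relations
\begin{gather}
(1-\s_2+\s_1\s_2)b'_1=(1-\s_1+\s_2\s_1)b'_2,\label{coc1}\\
(\s_l-1)b'_1=(\s_1-1)b'_l\qquad(l\le-1).\label{coc2}
\end{gather}

Put $\eta_M:=\sum_{s\ge M+2}s^2g(s)$. By \eqref{moment}, $\eta_M\to0$.
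Formulas \eqref{tail} and \eqref{bprime} give
$\|b'_1-P_3b'_1\|^2\le C\eta_M$. For $l\le-1$, formulas \eqref{coc2} and
\eqref{bprime} give
\[
(\s_l-1)b'_1=(\s_1-1)\sum_{t\ge1}\Delta_th_tb_l ,
\]
because $\s_1$ fixes the range of $P_1$. Therefore
\[
\sum_{l\le-1}\|Q_lb'_1\|^2\le C\sum_{l\le-1}\ \sum_{t\ge1}\
\sum_{u\ge t+M}g(u-l)\le C\eta_M .
\]
Indeed, a given value $s=u-l$ occurs at most $s^2$ times in the triple
sum. By the mirror image of Lemma~\ref{half}, the vector
$z_M:=P_{0,2}b'_1$ satisfies
\begin{equation}\label{close}
\|z_M-b'_1\|^2\le C\eta_M,\qquad Q_1z_M=z_M .
\end{equation}
We shall not need any bound on $\|z_M\|$.

\smallskip\noindent
\textbf{3.} \emph{The vector $z_M$ is close to a coboundary.}
Consider the spaces $K^p=W_{0,p}$ and the operators
$D_i=R_i-T\Lambda_i=R_i-\Lambda_iT$. By Lemma~\ref{rel}, $d^2=0$.
By Lemmas \ref{rel} and \ref{tame}(a) and their mirror images, all
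$\Omega_{ij}$ vanish. Explicitly,
\begin{align*}
dw&=(\s_1-1)(w+Tw)&&(w\in K^1),\\
dz&=(1-\s_2+\s_1\s_2)z-(1-\s_1+\s_2\s_1)Tz&&(z\in K^2).
\end{align*}
Thus $dz_M\to0$ by \eqref{coc1} and \eqref{close}. Let $z_M^\perp$ be the
component of $z_M$ orthogonal to $dK^1$. Then $d^*z_M^\perp=0$ and
$dz_M^\perp=dz_M$. Also $Q_1z_M^\perp=z_M^\perp$, since $dK^1$ lies in
the range of $Q_1$. Lemma~\ref{weitz} and Lemma~\ref{pass}, applied with
$z'=Tz_M^\perp$, give
\begin{equation}\label{perp}
\|z_M^\perp\|=\|Q_1z_M^\perp\|\le C\|dz_M\|\longrightarrow0 .
\end{equation}

\smallskip\noindent
\textbf{4.} \emph{The contradiction.}
The operator $\s_1-1$ is invertible on the range of $Q_1$. Choose $\zeta$
with $(\s_1-1)^*\zeta=y_1$. Then $\langle b_1,\zeta\rangle=1$, and
\[
\langle b_1-b'_1,\zeta\rangle=\sum_t\langle(\s_1-1)v_t,\zeta\rangle
=\sum_t\langle v_0,y_{1-t}\rangle .
\]
This series converges absolutely, by \eqref{term} and the
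Cauchy--Schwarz inequality. Its sum is zero by \eqref{harm}. Hence
\eqref{close} gives $\langle z_M,\zeta\rangle\to1$.

A vector $w\in K^1$ is orthogonal to $y_j$ for $j\ne0,1$. Thus
$\langle dw,\zeta\rangle=\langle w,y_0+y_1\rangle=0$, again by
\eqref{harm}. It follows that
$\langle z_M^\perp,\zeta\rangle=\langle z_M,\zeta\rangle\to1$, which
contradicts \eqref{perp}.
\end{proof}

\begin{corollary}\label{square}
In an admissible representation of $\Br_m$, let $P'$, $P''$ and $P$ be
the projections onto the invariants of $\Br'_{m-1}$, $\Br_{m-1}$ and
$\Br_m$, respectively. Then
\[
\|P'\s_1P'-P\|=\|P''P'-P\|\le\varepsilon_m:=C_0\,e^{-\sqrt m/C_0},
\]
where $C_0$ depends only on $\theta$.
\end{corollary}

\begin{proof}
We may assume that $P=0$ and that $m\ge n_0$ is large. With
$T=\s_1\cdots\s_{m-1}$, we have $P''=T^{-1}P'T$ and $TP'=\s_1P'$. This
proves the equality of the two norms.

Let $f,f'$ be unit vectors in the range of $P'$, and put
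$k=\lfloor m/2\rfloor$. The vector $f_k:=T^kf=\s_k\cdots\s_1f$ satisfies
$\langle f_k,f'\rangle=\langle\s_1f,f'\rangle$. It is fixed by all $\s_l$,
$l\in\ZZ/m$, except possibly $\s_k$ and $\s_{k+1}$. By induction on $s$,
the vector $\Ham^sf_k$ is fixed by $\s_l$ for $l\notin[k-s,k+s+1]$.
For $s\ge1$ it therefore lies in the sum of the ranges of the $Q_j$ with
$k-s<j\le k+s$. If $s\le k-1$, all these $Q_j$ annihilate $f'$. Thus
\[
\langle f_k,f'\rangle=\langle F(\Ham)f_k,f'\rangle
\]
for every polynomial $F$ of degree at most $k-1$ with $F(0)=1$. The
spectrum of $\Ham$ lies in $[\gamma,m]$, so (A3) completes the proof.
\end{proof}

On the finite line, the first two bounds in Lemma~\ref{rel} are therefore
at most $\varepsilon_{c+1}$ and $\varepsilon_{a+1}$, respectively. On the
circle, all four bounds are at most $\varepsilon_{n-p+1}$.

\section{Cohomology of the Braid Groups}\label{secB}

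We begin with two exactness statements for the rows of the spectral
sequences of Lemma~\ref{ss}.

\begin{lemma}\label{one}
There is a constant $\kappa_0\ge1$ with the following property. Let $U$ be
an admissible representation of $\Br_m$, and let
$m-p\ge\kappa_0(p+1)$. Then the complex $V^p:=U^{\Br'_{m-p}}$, with
differential $d_R$, is exact in degree $p$. If a group $G$ acts unitarily
on $U$ and commutes with $\Br_m$, then every complex $H^q(G;V^\bullet)$
is also exact in degree $p$. The mirror images of these statements hold
for $d_\Lambda$.
\end{lemma}

\begin{proof}
Consider the chain map $\Phi=R_0^*d_R+d_RR_0^*$. In degree $p$,
\[
\Phi=1+\sum_{i=1}^p(-1)^i\bigl(R_0^*R_i-R_{i-1}R_0^*\bigr),
\qquad\text{so}\qquad\|\Phi-1\|\le p\,\varepsilon_{m-p+1}.
\]
For a suitable $\kappa_0$, the map $\Phi$ is therefore invertible in
degrees $p$ and $p+1$. If $d_Rz=0$ in degree $p$, then
$d_R\Phi^{-1}z=0$, and hence $z=d_RR_0^*\Phi^{-1}z$. All these maps
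commute with $G$, so the argument also applies to $H^q(G;V^\bullet)$.
\end{proof}

\begin{lemma}\label{two}
There is a constant $n_1\ge24$ with the following property. Let
$n\ge n_1$, and let $L$ be an admissible representation of $\Br_n$ with
$L^{\Br_n}=0$. Put $a_0=\lceil2n/3\rceil$ and $c_0=\lfloor n/6\rfloor$.
Then the quotient complex
\[
K^p:=\bigoplus_{a+p+c=n,\ a\ge a_0,\ c\ge c_0}W_{a,p},
\qquad d=d_R-d_\Lambda,
\]
is exact in all degrees $p\le n/12$.
\end{lemma}

\begin{proof}
Write $a'=a-a_0$ and $c'=c-c_0$. In degree $p$ we have $a'+c'\ge1$.
Rescaling the summands by $\sqrt{a'!\,c'!}$ transforms $d$ into
$\sum(-1)^iD_i$, where
\[
D_i=\sqrt{c'}\,R_i-\sqrt{a'}\,\Lambda_i\qquad\text{on }W_{a,p}.
\]
The coefficients vanish exactly where the complex is truncated, so this
formula holds on every summand.

In $\Omega_{ij}$, the mixed terms cancel by Lemma~\ref{rel}. Hence
$\Omega_{ij}$ preserves each $W_{a,p}$ and acts on it as
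\[
(c'+1)R_iR_j^*-c'R_{j+1}^*R_i+(a'+1)\Lambda_i\Lambda_j^*
-a'\Lambda_{j+1}^*\Lambda_i .
\]
This differs from $R_iR_j^*+\Lambda_i\Lambda_j^*$ by an operator of norm
at most $n\varepsilon_{c_0}$. For $z=(z_a)\in K^p$, we conclude that
\[
\Omega(z)\ge\sum_a\bigl(\|d_R^*z_a\|^2+\|d_\Lambda^*z_a\|^2\bigr)
-p^2n\varepsilon_{c_0}\|z\|^2 .
\]
By Lemma~\ref{weitz}, the number $\mu:=\max_i\|D_iz\|$ satisfies
\begin{equation}\label{mu}
\mu^2\le2n\bigl(\|dz\|^2+\|d^*z\|^2+n^3\varepsilon_{c_0}\|z\|^2\bigr).
\end{equation}

If $c'\ge1$, the component of $D_iz$ in $W_{a,p+1}$ is
\begin{equation}\label{comp}
\sqrt{c'}\,R_iz_a-\sqrt{a'+1}\,\Lambda_iz_{a+1}.
\end{equation}
Lemma~\ref{pass} then gives $\|\s_lz_a-z_a\|\le Cn\mu$ for $1\le l<n$.
The element $\s_0=T^{-1}\s_1T$ is a word of length $2n-1$ in these
generators. Theorem~\ref{gap} therefore gives $\|z_a\|\le Cn^2\mu$.
The same bound holds for the component with $c'=0$, by \eqref{comp} with
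$c'=1$. Thus $\|z\|^2\le Cn^5\mu^2$.

Since $n^9\varepsilon_{c_0}\to0$, inequality \eqref{mu} now implies
$\|z\|^2\le Cn^6(\|dz\|^2+\|d^*z\|^2)$ for all large $n$. Exactness
follows from (A4).
\end{proof}

\begin{theorem}\label{thB}
There is a constant $\kappa$, depending only on $\theta$, such that for
every admissible representation $L$ of $\Br_n$ and $n\ge\kappa(k+1)$, the
inclusion $L^{\Br_n}\subset L$ induces an isomorphism
\[
H^k(\Br_n;\CC)\otimes L^{\Br_n}\cong H^k(\Br_n;L).
\]
\end{theorem}

\begin{proof}
Put $r=n_0$ and $\kappa=100(r+\kappa_0+n_1)$. We use induction on $k$,
for all $n$ and $L$ at once. The case $k=0$ is trivial. Let $k\ge1$.
Splitting off the invariants, we may assume that $L^{\Br_n}=0$.

By the induction hypothesis and Arnold's theorem, for $q<k$,
$a\ge\kappa(q+1)$ and every admissible $U$ we have
\begin{equation}\label{ind}
H^q(\Br_a;U)=\begin{cases}U^{\Br_a}&\text{if }q=0,1,\\
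0&\text{if }q\ge2.\end{cases}
\end{equation}
Under these identifications, $\St^*$ is the inclusion of invariants.

The spectral sequences of Lemma~\ref{ss} converge to zero. In either of
them, $E_2^{0,k}$ therefore vanishes as soon as
\begin{equation}\label{goal}
E_2^{p,q}=0\qquad\text{for }p\ge2,\quad q\ge0,\quad p+q=k+1 .
\end{equation}
For such $p$ and $q$, we have $q<k$ and
\begin{equation}\label{room}
n\ge\kappa p,\qquad n-\kappa(q+1)\ge\kappa(p-1).
\end{equation}

\smallskip\noindent
\textbf{1.} \emph{Restriction to $\Br_{n-r}$ is injective in degree $k$.}
Let $n-r<m\le n$, and consider \eqref{ss1} for the group $\Br_m$. In the
columns $p-1,p,p+1$, the number of strands is at least $n-r-p$. By
\eqref{room}, formula \eqref{ind} applies there. In these columns, row
$q$ is therefore either zero or the complex of Lemma~\ref{one} with
differential $d_\Lambda$. Since $m-p\ge\kappa_0(p+1)$, condition
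\eqref{goal} holds. Thus
\[
\ker\bigl(H^k(\Br_m;L)\to H^k(\Br_{m-1};L)\bigr)=E_2^{0,k}=0 .
\]

\smallskip\noindent
\textbf{2.} \emph{Condition \eqref{goal} holds for \eqref{ss2}.}
Suppose first that $q\ge2$. By \eqref{ind}, only summands with
$a<\kappa(q+1)$ occur in row $q$. Filter this row by $a$. The quotients
are the complexes $H^q(\Br_a;V^\bullet)$ of Lemma~\ref{one}, truncated by
the condition $c\ge r$. In column $p$, \eqref{room} gives
\[
c=n-a-p>\kappa(p-1)-p\ge\max\{r+1,\kappa_0(p+1)\}.
\]
Hence the truncation has no effect there, and every quotient is exact in
degree $p$.

Now let $q\in\{0,1\}$, and let $a_0,c_0$ be as in Lemma~\ref{two}.
We divide the row into three parts.
\begin{itemize}
\item[--] The summands with $a<a_0$ form a subcomplex. In column $p$ they
have $c\ge n/3-p\ge\max\{r+1,\kappa_0(p+1)\}$. This subcomplex is exact in
degree $p$ by the preceding argument.
\item[--] The quotient by it consists of the spaces $W_{a,p}$ with
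$a\ge a_0$ and $c\ge r$. For $q=1$ this uses \eqref{ind}, which applies
because then $k\ge2$ and $a_0\ge2\kappa$. The summands with $c<c_0$ form
a subcomplex of this quotient. Filter it by $c$. In column $p$ we have
$a>5n/6-p\ge\max\{a_0+1,\kappa_0(p+1)\}$. Hence it is exact in degree $p$,
by Lemma~\ref{one} for $d_\Lambda$.
\item[--] The remaining quotient is the complex of Lemma~\ref{two}. It is
exact in degree $p$, since $p\le n/\kappa\le n/12$.
\end{itemize}
This proves \eqref{goal}, and so $E_2^{0,k}=0$ in \eqref{ss2}.

\smallskip\noindent
\textbf{3.} \emph{Conclusion.}
Let $u\in H^k(\Br_n;L)$. For $a\le n-r$, let $u_a\in H^k(\Br_a;L)$ be its
restriction, and put $c=n-a$. The group $\Br'_c$ centralizes $\Br_a$, and
its action through the coefficients fixes $u_a$. Hence $u_a$ is
annihilated by $\sum_{j\in\ZZ/c}(2-\s_j-\s_j^{-1})$, where the $\s_j$ are
now the generators \eqref{cyc} of $\Br'_c$. By Theorem~\ref{gap} and
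\eqref{adm}, this operator is invertible on the orthogonal complement of
$L^{\Br'_c}$. Therefore $u_a$ belongs to the direct summand
$H^k(\Br_a;L^{\Br'_c})$.

Since $\St^*u_{a+1}=u_a$, the family $(u_a)$ is an element of
$E_2^{0,k}$ in \eqref{ss2}. By Step~2 it is zero. In particular
$u_{n-r}=0$, and Step~1 gives $u=0$.
\end{proof}

\begin{corollary}\label{finB}
Let $m$ be odd, and let $\Gamma\subset\Br_n$ be a subgroup of finite index
containing all conjugates of $\s_1^m$. Then
$H^q(\Gamma;\QQ)\cong H^q(\Br_n;\QQ)$ for $n\ge\kappa(q+1)$, where
$\kappa$ depends only on $m$.
\end{corollary}

\begin{proof}
The eigenvalues of $\s_1$ on $L=\CC[\Br_n/\Gamma]$ are $m$-th roots of
unity. Since $m$ is odd, $L$ is $\theta$-admissible with $\theta=1/m$.
By Shapiro's lemma, $H^q(\Gamma;\CC)=H^q(\Br_n;L)$. Since
$L^{\Br_n}=\CC$, the claim follows from Theorem~\ref{thB}.
\end{proof}

\begin{corollary}\label{hur}
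Let $m$ be odd. Let $X$ be a conjugacy class of involutions in a finite
group, with $(xy)^m=1$ for all $x,y\in X$. Then every component of the
Hurwitz space of the $\Br_n$-set $X^n$ has the rational homology of a
circle in degrees $q\le n/\kappa-1$, where $\kappa$ depends only on $m$.
\end{corollary}

\begin{proof}
A generator sends $(x,y)$ to $(gx,gy)$, where $g=xy$, and it preserves
$g$. Its $m$-th power therefore acts trivially. Each component is a
classifying space of the stabilizer of a point of $X^n$, so
Corollary~\ref{finB} applies.
\end{proof}

This includes the Hurwitz spaces of the groups $A\rtimes\ZZ/2$, with $A$
abelian of odd order, that occur in the Cohen--Lenstra problem. Their
stable homology was found in \cite{LL1}. Corollary~\ref{hur} shows that
the range depends only on the exponent of $A$.

\begin{remark}\label{sharp}
(a) For even $m$, the pure braid group contains all conjugates of
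$\s_1^m$. Hence Corollary~\ref{finB} fails for such $m$, already in
degree one.

(b) The character $\s_i\mapsto-e^{2\pi\sqrt{-1}/3}$ is $1$-admissible. It
has nonzero cohomology in degree $n/3$ when $3$ divides $n$; see
\cite{DPS}. Thus the range in Theorem~\ref{thB} cannot be better than
linear.

(c) At $t=e^{2\pi\sqrt{-1}/n}$, the reduced Burau representation is a
nonsplit extension with a trivial factor and an irreducible unitary
factor; see \cite{McM}. The latter or its dual has nonzero first
cohomology. The eigenvalues of $\s_1$ on it are $1$ and $-t^{\pm1}$.
Thus $\kappa$ must grow at least in proportion to $1/\theta$.
\end{remark}

\section{Cohomology of the Groups
\texorpdfstring{$\Cg_n$ and $\At_n$}{C and affine A}}\label{secC}

In this section and the next, we enlarge $\kappa$ when necessary. It
still depends only on $\theta$.

\begin{theorem}\label{thC}
Let $L$ be an admissible representation of $\Cg_n$, and let
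$n\ge\kappa(k+1)$. Then $H^k(\Cg_n;L)\cong H^k(\Cg_n;L^{\At_n})$.
If $\dim L<\infty$, this space is $H^k(\Cg_n;\CC)\otimes L^{\Cg_n}$.
\end{theorem}

\begin{proof}
Order the generators as $\tau,\s_1,\dots,\s_{n-1}$. Filter the complex of
Theorem~\ref{salvetti} by the length $p$ of the longest initial segment
contained in $J$. This gives a spectral sequence
\[
E_1^{p,q}=H^q(\Br'_{n-p};L)\ \Longrightarrow\ H^{p+q}(\Cg_n;L).
\]
The shortest coset representatives for the inclusion of Coxeter groups
$C_p\subset C_{p+1}$ lift to the elements
\[
\s_{i+1}\cdots\s_p\qquad\text{and}\qquad
\s_i\cdots\s_1\tau\s_1\cdots\s_p,\qquad 0\le i\le p.
\]
Their lengths are $p-i$ and $p+i+1$. On the space
$W_{0,p}=L^{\Br'_{n-p}}$ of the circle setting, they act as $R_i$ and
$T\Lambda_i$. Theorem~\ref{thB} therefore describes $E_1$ for
$p\le k+1$ and $q\le k$. The rows $q\ge2$ vanish, and each of the rows
$q=0,1$ is, up to signs, the complex
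\begin{equation}\label{circle}
K^p=W_{0,p},\qquad d=\sum_{i=0}^p(-1)^iD_i,\qquad D_i=R_i-T\Lambda_i .
\end{equation}

The subspace $L^{\At_n}$ is a direct summand of the representation $L$.
To prove the first assertion, we may thus assume that it is zero, and we
must show that \eqref{circle} is exact for $p\le k$. By
Lemma~\ref{rel} and Corollary~\ref{square},
$\|\Omega_{ij}\|\le4\varepsilon_{n-p+1}$. For $z\in K^p$,
Theorem~\ref{gap} and Lemmas \ref{pass} and \ref{weitz} give
\begin{align*}
\gamma\|z\|^2\le\sum_{l=0}^p\|Q_lz\|^2&\le Cn^3\max_i\|D_iz\|^2\\
&\le Cn^4\bigl(\|dz\|^2+\|d^*z\|^2+n^2\varepsilon_{n-p+1}\|z\|^2\bigr).
\end{align*}
Since $n-p\ge n/2$, the last term can be absorbed into the left-hand side
once $\kappa$ is large. Exactness follows from (A4).

If $\dim L<\infty$, then $L^{\At_n}$ is a sum of characters
$\s_i\mapsto1$, $\tau\mapsto t$. For such a character, the differential
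in \eqref{circle} is $1-t$ for even $p$ and zero for odd $p$. The complex
is therefore exact unless $t=1$. This proves the second assertion.
\end{proof}

\begin{theorem}\label{thA}
Let $L$ be an admissible representation of $\At_n$, and let
$n\ge\kappa(k+1)$. Then
$H^k(\At_n;L)\cong H^k(\At_n;\CC)\otimes L^{\At_n}$.
\end{theorem}

\begin{proof}
We may assume that $L^{\At_n}=0$. The subgroup
$\At_n\times\langle T^n\rangle$ has index $n$ in $\Cg_n$. Let $T^n$ act
trivially on $L$, and let $L'$ be the induced representation of $\Cg_n$.
Its restriction to $\At_n$ is a sum of $n$ copies of $L$, twisted by
rotations of the generators. Hence $L'$ is admissible and has no
$\At_n$-invariant vectors. By Theorem~\ref{thC}, Shapiro's lemma and the
K\"unneth formula,
\[
0=H^k(\Cg_n;L')\cong H^k(\At_n;L)\oplus H^{k-1}(\At_n;L).\qedhere
\]
\end{proof}

The proof of Corollary~\ref{finB} now applies to $\Cg_n$ and $\At_n$ as
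well. This completes the proof of the Finiteness Theorem.

\section{Cohomology of the Groups \texorpdfstring{$\Dg_n$}{D}}\label{secD}

Let $n\ge4$, and let $X$ be the quotient of
$\{x\in\CC^n:\ x_i\ne\pm x_j\text{ for }i\ne j\}$ by the Coxeter group
$D_n$. It is a classifying space of $\Dg_n$ \cite{Deligne}. Let
$Z\subset X$ be the hypersurface $x_1\cdots x_n=0$.

At most one coordinate can vanish, so $Z$ is smooth. The stabilizer of
the hyperplane $x_1=0$ acts on it as the Coxeter group $C_{n-1}$, and $Z$
is the space of regular orbits of this action. Thus $Z$ is a classifying
space of $\Cg_{n-1}$, and the inclusion $Z\subset X$ defines a
homomorphism $\Cg_{n-1}\to\Dg_n$. It sends $\s_1$ to a meridian of the
discriminant. Hence admissible representations of $\Dg_n$ pull back to
admissible representations of $\Cg_{n-1}$.

\begin{theorem}\label{thD}
Let $L$ be an admissible representation of $\Dg_n$ with $L^{\Dg_n}=0$,
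and let $n\ge\kappa(k+1)$. Then
\[
H^k(\Dg_n;L)\cong H^{k-2}\bigl(\Cg_{n-1};L^{\At_{n-1}}\bigr).
\]
If $\dim L<\infty$, this space is
$H^{k-2}(\Cg_{n-1};\CC)\otimes L^{\Cg_{n-1}}$.
\end{theorem}

\begin{proof}
The complement $U=X\setminus Z$ is a double covering of the regular orbit
space of type $C_n$. Its fundamental group is generated by $\At_n$ and
$\tau^2$, and $\tau^2$ is a meridian of $Z$. Hence $\At_n$ maps onto
$\Dg_n$. Each $\s_j$ goes to a meridian of the discriminant.

It follows that the representation of $\Cg_n$ induced from the
$\pi_1(U)$-module $L$ is admissible and has no $\At_n$-invariant vectors.
By Theorem~\ref{thC} and Shapiro's lemma, $H^q(U;L)=0$ for $q\le k$.
The Gysin sequence
\[
H^{k-1}(U;L)\longrightarrow H^{k-2}(Z;L)\longrightarrow H^k(X;L)
\longrightarrow H^k(U;L)
\]
gives $H^k(\Dg_n;L)\cong H^{k-2}(\Cg_{n-1};L)$. It remains to apply
Theorem~\ref{thC} to $\Cg_{n-1}$.
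\end{proof}

\begin{corollary}
Let $m$ be odd, and let $\Gamma\subset\Dg_n$ be a subgroup of finite index
containing all conjugates of $\s_1^m$. Let $e$ be the number of components
of the preimage of $Z$ in the corresponding covering of $X$. Then, for
$n\ge\kappa(q+1)$ with $\kappa$ depending only on $m$,
\[
\dim_\QQ H^q(\Gamma;\QQ)=\begin{cases}1&\text{if }q=0,1,\\
e-1&\text{if }q=2,\\ 2(e-1)&\text{if }q\ge3.\end{cases}
\]
\end{corollary}

\begin{proof}
Write $\CC[\Dg_n/\Gamma]=\CC\oplus L$. Then $\dim L^{\Cg_{n-1}}=e-1$.
In the range considered, the Betti numbers of $\Dg_n$ are
$1,1,0,0,\dots$, and those of $\Cg_{n-1}$ are $1,2,2,\dots$; see
\cite{Gor,W}. Now apply Theorem~\ref{thD}.
\end{proof}

\section*{Appendix. Four Facts from Analysis}

\noindent
\textbf{(A1)} \emph{Hardy's inequality} \cite[Theorem~331]{HLP}.
For nonnegative numbers $a_l$,
\[
\sum_{k\ge1}\Bigl(\sum_{l\ge k}a_l\Bigr)^2\le4\sum_{l\ge1}l^2a_l^2 .
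\]

\noindent
\textbf{(A2)} \emph{Ultraproducts.} Continuous functional calculus for
unitary operators commutes with ultraproducts of Hilbert spaces. The set
$\Sigma_\theta$ is closed, and $1$ is an isolated point of it. Hence
ultraproducts preserve admissibility and the projections $Q_j$. If a
bounded self-adjoint operator commutes with a unitary operator, each of
its spectral values is the first coordinate of a point of their joint
spectrum. In an ultrapower, every such point is realized by a common
eigenvector.

\smallskip\noindent
\textbf{(A3)} \emph{Chebyshev polynomials.} For $0<\gamma<m$ and an
integer $s\ge0$, there is a polynomial $F$ of degree $s$ with $F(0)=1$
and $|F|\le2\exp\bigl(-2s\sqrt{\gamma/m}\bigr)$ on $[\gamma,m]$. One takes
the normalized Chebyshev polynomial of this interval.

\smallskip\noindent
\textbf{(A4)} \emph{A criterion for exactness.} Let $(K,d)$ be a complex
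of Hilbert spaces with bounded differentials. Suppose that
$\|dz\|^2+\|d^*z\|^2\ge\delta\|z\|^2$ on $K^p$ for some $\delta>0$. Then
$K$ is exact in degree $p$. Indeed, $dd^*+d^*d$ is invertible on $K^p$,
so a cocycle can be written as $dd^*w+d^*dw$. The second summand is then
a cocycle orthogonal to all cocycles, and so it is zero.

\end{document}
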